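\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\f}{\varphi}\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}\newcommand{\tom}{\widetilde\omega}
\newcommand{\la}{\lambda}\newcommand{\al}{\alpha}
\newcommand{\del}{\partial}\newcommand{\ii}{{\rm i}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
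\newcommand{\cT}{\mathcal T}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bT}{\mathbf T}\newcommand{\bR}{\mathbf R}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sA}{\mathsf A}\newcommand{\sL}{\mathsf L}
\newcommand{\sE}{\mathsf E}\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf k}\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}\newcommand{\st}{\mathsf s}
\newcommand{\pp}{\mathsf p}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Almost-periodic solutions for the gravity water waves equations in infinite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinite dimensional invariant tori for the space periodic, pure gravity water waves equations in infinite depth. The tori accumulate at most Stokes waves of small amplitude. They are filled by smooth global solutions which are almost-periodic, and not quasi-periodic, in time. The system is autonomous and quasi-linear, and it has no external parameters. We add the frequencies one at a time, by a Nash--Moser scheme which requires no smallness of the torus already constructed. The scheme rests on an exact Egorov identity for the linearized operator and on the twist produced by a short wave riding on the previous ones.
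\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with water waves that oscillate in time with infinitely many independent frequencies.

Most of what is known for all times about space periodic water waves comes from special solutions. The traveling waves of Stokes were constructed rigorously a century ago \cite{LC}. For unsteady motions one meets small divisors. These were overcome for time periodic standing waves in \cite{PT,IPT,AB}, for quasi-periodic standing waves in \cite{BM,BBHM}, and for quasi-periodic traveling waves in \cite{FG,BFM,FMT}. The closest of these papers to ours is that of Feola and Giuliani \cite{FG}, which treats the same equations. In all these theorems the amplitude must be small in terms of the number of frequencies, so that this number cannot be sent to infinity.

Almost-periodic solutions of non-integrable PDEs were first obtained with the help of infinitely many external parameters; see \cite{B96,Po,B05,BCGP}. The parameters were removed for the nonlinear Schr\"odinger equation by Bernier, Gr\'ebert and Robert \cite{BGR}, and Bernier and Procesi \cite{BP} obtained tori of full dimension. Infinite dimensional tori are now also known for a perturbed mKdV equation \cite{WY} and for generalized Benjamin--Ono equations \cite{Hu}. In these models the nonlinearity has lower order than the linear part. There are also explicit examples, with vorticity, for the Euler equations without free boundary \cite{FM}.

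For a quasi-linear PDE, the first almost-periodic solutions are those of Corsi, Montalto and Procesi \cite{CMP}. They consider a forced Airy equation, and the frequencies of the forcing serve as parameters. Here we treat a quasi-linear system with neither forcing nor parameters, whose nonlinearity has \emph{higher} order than the linear part. We know of no earlier construction of almost-periodic water waves that are not quasi-periodic.

We consider a two dimensional, irrotational, infinitely deep perfect fluid with unit gravity and no surface tension. In the variables of Zakharov and Craig--Sulem the equations are
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},\qquad x\in\T=\R/2\pi\Z .
\end{equation}
Here $\eta$ is the elevation of the surface, $\psi$ is the trace of the velocity potential and $G(\eta)$ is the Dirichlet--Neumann operator. The Stokes wave of small amplitude $\la$ is a solution $U_\la(x-c_\la t)$ with elevation $\la\cos x+O(\la^2)$.

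Let $\T^\infty$ be the set of sequences of angles $\f=(\f_0,\f_1,\dots)$, with the product topology. Let $\Z^\infty_*$ be the set of finitely supported integer sequences, and put $|\ell|_1=\sum_i(1+i)|\ell_i|$ and ${\rm e}_0=(1,0,0,\dots)$.

\begin{defi}\label{torus}
Let $U=\sum_{\ell\in\Z^\infty_*}\widehat U(\ell)e^{\ii\ell\cdot\f}:\T^\infty\to\R^2$ satisfy
\[
|U|_s:=\sum_\ell(1+|\ell|_1)^s|\widehat U(\ell)|<\infty\qquad\text{for all } s.
\]
We call $U$ a non-resonant infinite dimensional invariant torus with frequency $\om=(\om_0,\om_1,\dots)$ if
\begin{enumerate}
\item $\om\cdot\ell\ne0$ for all $\ell\in\Z^\infty_*\setminus\{0\}$;
\item $(\eta,\psi)(t,x)=U(\f+\om t+x{\rm e}_0)$ is a smooth global solution of \eqref{WW} for every $\f$;
\item the map $\f\mapsto U(\f+\cdot\,{\rm e}_0)\in C^\infty(\T,\R^2)$ is injective.
\end{enumerate}
\end{defi}

Such a torus is homeomorphic to $\T^\infty$, and each of its solutions is dense in it and almost-periodic with values in $C^\infty(\T,\R^2)$. Since $U$ depends on every angle, the time frequencies of a solution span a module of infinite rank. So no solution is quasi-periodic.

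\begin{thm}[Main Theorem]\label{main}
There is a set $\mathcal E\subset(0,1)$, with $|\mathcal E\cap(0,\la)|/\la\to1$ as $\la\to0$, for which the following holds. For every $\la\in\mathcal E$, $s\ge0$ and $\delta>0$, the system \eqref{WW} has a non-resonant infinite dimensional invariant torus $U$ with
\[
|U-U_\la|_s+|\om_0+c_\la|\le\delta .
\]
\end{thm}

\begin{rmk}
The proof also shows that each of these Stokes waves is a limit of $C^\infty$ quasi-periodic tori of every finite dimension, at which the linearized equation is reducible and has purely imaginary spectrum. The amplitude does not shrink with the dimension. On the other hand, our infinite dimensional tori are built on a lacunary set of modes with very rapidly decreasing amplitudes. We do not claim that they have full dimension or that they are typical.
\end{rmk}

We follow the plan of P\"oschel \cite{Po}, also used in \cite{BB,BGR,BP}, and excite one new mode at each step. The constants of a step are unrelated to the size of the torus already constructed. That torus must therefore be treated as a \emph{large} solution, and this creates two problems.

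The first is to invert the linearized operator near a large torus, with tame estimates of all orders. We use the conformal variables of \cite{PT,IPT}. In \cite{IPT} the term of order $1/2$ is normalized by a change of time which depends on $x$. That destroys the evolution structure, and \cite{BM,BBHM} use instead a pseudo-differential flow together with a finite Egorov expansion. We show in Section \ref{sred} that the change of time is itself realized by a flow acting at fixed time, for which Egorov's theorem is \emph{exact} up to a smooth kernel. Moreover, as in \cite{FG,BFM}, the Melnikov conditions for traveling waves lose no space derivatives. The torus and its Floquet reduction can then be found together, by one Nash--Moser iteration with an approximate inverse in the sense of Zehnder \cite{Ze}.

The second problem is to keep the frequencies non-degenerate forever. We propagate one open condition of R\"ussmann type \cite{Ru}. It involves the frequencies and one more invariant $\kappa$, the constant term in the high frequency expansion of the Floquet exponents. The invariant $\kappa$ excludes the resonances of the new mode (Section \ref{ssite}). Once that mode is excited (Section \ref{scont}), the condition is restored by the amplitude dependence of its frequency, which we compute for large wave number in Section \ref{stwist}. The induction is started in Section \ref{sstokes}.

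\section{Functional setting}

We work on finite dimensional tori, with $\f=(\f_0,\dots,\f_n)=(x,\theta)\in\T\times\T^n$. We write $\av\ell=1+|\ell|$ for an integer vector and $\av f$ for the mean of a function. The space $C^\infty(\T^{n+1})$ is graded by $\|f\|_s=\sum_\ell\av\ell^s|\widehat f(\ell)|$.

\medskip\noindent{\bf Tame maps.}
A continuous map $A$ between open sets of graded Fr\'echet spaces is \emph{tame} if, near each point, $\|A(X)\|_s\le C_s(1+\|X\|_{s+s_0})$ for all $s$. Here $s_0$ and the neighborhood do not depend on $s$. The map is \emph{smooth tame} if all its derivatives exist and are tame. By \cite[\S II.2 and Theorem II.3.1.1]{Ham}, this class is closed under composition. It contains nonlinear differential operators, composition of functions and inversion of diffeomorphisms. It also contains the inverse of a smooth tame family of linear isomorphisms, provided that inverse is tame.

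Given a map $\cF(X)$, we write $O(\cF)$ for a vector or a linear operator of the form $B(X)[\cF(X)]$, where $B$ is smooth tame and linear in the bracket.

\medskip\noindent{\bf Parameter dependence.}
A smooth map with values in $\R^d$ is \emph{non-degenerate} at a point if its partial derivatives of orders one and two at that point span $\R^d$. This is an open condition. We often use that a smooth function vanishing on a set vanishes to infinite order at the Lebesgue density points of the set.

\medskip\noindent{\bf Linear operators.}
Let $D=-\ii\del_x$ and $H=-\ii\sgn D$, so that $|D|=H\del_x$. Let $\Lambda=|D|^{1/2}+\pi_0$, where $\pi_0$ is the mean in $x$. We denote by $\cS^d$ the space of scalar or $2\times2$ symbols $A(\f,j)$, $j\in\Z$, such that
\[
\|A\|_{d,s}:=\sum_\ell\av\ell^s\sup_j\av j^{-d}|\widehat A(\ell,j)|<\infty\qquad\text{for all }s .
\]
A symbol is identified with the operator $e^{\ii\ell\cdot\f}\mapsto A(\f,\ell_0)e^{\ii\ell\cdot\f}$, which acts in $x$ at fixed $\theta$. One has $\widehat{AB}(\ell,j)=\sum_{\ell'}\widehat A(\ell-\ell',j+\ell'_0)\widehat B(\ell',j)$. Hence the product $\cS^d\times\cS^{d'}\to\cS^{d+d'}$ is tame, and so is $[\Lambda,\cdot\,]:\cS^0\to\cS^{-1/2}$.

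An operator is \emph{smoothing} if it has a $C^\infty$ kernel $K(\theta,x,x')$. Such kernels embed tamely in $\cS^{-1/2}$. The commutator $[H,f]$ is smoothing, with kernel $\frac1{2\pi}\cot\frac{x-x'}2\,(f(x')-f(x))$. If $\cB$ is the composition with an increasing diffeomorphism in $x$ with inverse $g$, then $\cB^{-1}H\cB-H$ is smoothing, with kernel
\[
-\frac1\pi\,\del_{x'}\log\frac{\sin\frac12(g(x)-g(x'))}{\sin\frac12(x-x')} .
\]
These kernels are smooth tame functions of $f$ and $g$.

Let $\bT$ be the space of matrix symbols $T=T_\infty+T'$, where $T'\in\cS^{-1/2}$ and $T_\infty$ is diagonal and independent of $j$ on each of the sets $j\ge0$ and $j<0$. It is graded by the norms of the two summands. Let $\bR$ be defined in the same way, except that the off-diagonal entries are only required to lie in $\cS^0$. Then $\bT$ is an algebra and $\bR$ is a $\bT$-bimodule, with tame products.

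The invertible elements of $\bT$ form an open set, on which inversion is smooth tame. Indeed, suppose that $T_\infty$ is invertible and that $T$ is invertible in the Banach algebra with norm $\|\cdot\|_{0,0}$. The $\del_{\f_i}$ are derivations of this algebra, so Leibniz' rule and interpolation give tame bounds for $T^{-1}$ in $\cS^0$. Then $T^{-1}-T_\infty^{-1}=T^{-1}(1-TT_\infty^{-1})\in\cS^{-1/2}$, where $T_\infty^{-1}$ is the pointwise inverse.

\medskip\noindent{\bf Conformal variables.}
For a pair of real functions $u=(y,\psi)$ set
\[
z=x+(H+\ii)y,\qquad\Psi=(1-\ii H)\psi,\qquad q=\Psi_x/z_x ,
\]
and assume $\Re z_x>0$. We call a function \emph{holomorphic} if it has no positive Fourier modes in $x$; thus $z-x$, $\Psi$, $1/z_x$ and $q$ are holomorphic. The function $z$ extends to a conformal map of the lower half plane onto the region below a graph $\eta$. There $\Psi$ is the complex potential and $\bar q$ is the velocity. This correspondence with the variables of \eqref{WW} is one-to-one and commutes with translations in $x$.

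Given $\om\in\R^{n+1}$, a dot denotes $\om\cdot\del_\f$, and $\dot z:=\om\cdot\del_\f(z-x)$. The kinematic and Bernoulli conditions for $u(\f+\om t+x{\rm e}_0)$ read
\begin{equation}\label{F}
F(u,\om):=\Big(\Im(\dot z\,\bar z_x)-|D|\psi,\ \ \dot\psi-\Re(q\dot z)+\tfrac12|q|^2+y+\om_{-1}\Big)=0 .
\end{equation}
The Bernoulli constant $\om_{-1}$ is one more unknown, which we leave implicit in the notation. Adding it to $y$ turns a solution of \eqref{F} into a solution of \eqref{WW}. Define
\[
b=\Re\frac{\bar q-\dot z}{z_x},\quad D_t=\om\cdot\del_\f+b\del_x,\quad a=\Re\frac{1+\ii D_tq}{\bar z_x},\quad
\cL=\begin{pmatrix}D_t+b_x&-|D|\\ a&D_t\end{pmatrix}.
\]
For a variation $\hat u$, with corresponding variations $\hat z,\hat\Psi,\hat q$, set
\[
\cM\hat u=(w,\phi):=\big(\Im(\hat z\,\bar z_x),\ \hat\psi-\Re(q\hat z)\big).
\]
The next lemma is essentially contained in \cite{PT,IPT}.

\begin{lemma}\label{lin}
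The operator $\cM$ has a smooth tame inverse, and $\del_uF=\cL\cM+O(F)$. If $F=0$, then
\begin{equation}\label{euler}
\bar q=\dot z+bz_x,\qquad(1+\ii D_tq)z_x=a|z_x|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\hat z/z_x$ is holomorphic with imaginary $x$-mean, and $\hat\Psi-q\hat z$ is holomorphic with real part $\phi$. Hence
\begin{equation}\label{Minv}
\hat z=z_x(H+\ii)\frac w{|z_x|^2},\qquad (1-\ii H)\phi_x=\hat qz_x-q_x\hat z .
\end{equation}
The first formula inverts $\cM$. Write $F=(F^1,F^2)$. Since $\Im((\bar q-\dot z)\bar z_x)=-F^1$, the first identity in \eqref{euler} holds up to $O(F)$. Therefore, up to $O(F)$,
\begin{align*}
\hat F^1&=\dot w-\del_x\Im(\hat z\,\overline{\dot z})+\Im\hat\Psi_x=\dot w+(bw)_x-|D|\phi,\\
\hat F^2&=\dot\phi+\Re(\dot q\hat z)+b\Re(\hat qz_x)+\hat y=D_t\phi+\Im\big((1+\ii D_tq)\hat z\big).
\end{align*}
The second computation also applies to $\hat z=z_x$, $\hat\Psi=\Psi_x$, for which $\phi=0$ and $\hat F^2=\del_xF^2$. So $(1+\ii D_tq)z_x$ is real up to $O(F)$, and the lemma follows.
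\end{proof}

\noindent{\bf Symmetries.}
The reversor acts on $(y,\psi)$, and likewise on $(w,\phi)$, by $(y,\psi)\mapsto(y,-\psi)(-\f)$. We also use complex variables $\zeta=(\zeta_+,\zeta_-)$. There \emph{real} means $\zeta_-=\bar\zeta_+$, and the reversor is $\zeta\mapsto(\zeta_-,\zeta_+)(-\f)$. A vector is \emph{even} or \emph{odd} if the reversor multiplies it by $1$ or $-1$. An operator is even or odd if it commutes or anticommutes with the reversor. We always take $u$ even. Then $a,b$ are even functions, $\cM$ is even, and $F,\cL$ are odd. All the unknowns and equations below are restricted to the corresponding real symmetric subspaces.

\section{The iterative scheme}

Together with a torus we look for a reduction of $\cL$ to constant coefficients. The unknown is
\[
X=(u,\om;\ \beta,\tom_0;\ \sigma,m;\ T,r,N).
\]
Here $\beta,\sigma$ are odd real functions and $\tom_0,m$ are real numbers. We set
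\[
\al=x+\beta,\qquad\cB f=f(\al,\theta),\qquad\tom=(\tom_0,\om_1,\dots,\om_n),\qquad\del_t=\tom\cdot\del_\f,
\]
and from now on $f_t$ means $\del_tf$. We assume that $\Re z_x$, $a$, $\al_x$, $m$ and $1+\sigma_t$ are positive. The first three equations are
\begin{equation}\label{F123}
\cF_1:=F=0,\qquad\cF_2:=D_t\al-\tom_0=0,\qquad\cF_3:=m(1+\sigma_t)-\cB^{-1}\sqrt{a\al_x}=0 .
\end{equation}
In Section \ref{sred} we prove the following.

\begin{prop}\label{red}
There are an even invertible operator $W$ and an odd symbol $P\in\bR$, both real, such that
\[
\cL W=W\cL_\sharp+O(\cF_2,\cF_3),\qquad\cL_\sharp:=\del_t+\ii m\diag(1,-1)|D|^{1/2}+P .
\]
The operator $W$ acts in $x$ at fixed $\theta$. Moreover $W^{\pm1}$ and $P$ are smooth tame functions of $(\tom,m,\beta,\sigma)$.
\end{prop}

Fix a set $S\subset\Z$ with $n+2$ elements. Let $e_j^+=(e^{\ii jx},0)$, $e_j^-=(0,e^{-\ii jx})$, and let $E_S$ be the span of the $e_j^\pm$ with $j\in S$. Let $\Pi$ be the Fourier projection on the $\theta$-independent functions with values in $E_S$. The remaining unknowns are:
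\begin{itemize}
\item an even invertible $T\in\bT$, such that the diagonal entries of $T_\infty$ have continuous logarithms;
\item an element $r$ of the Banach space of real sequences $r_j=r_\pm+O(|j|^{-1/2})$, $j\notin S$, $j\to\pm\infty$;
\item an odd operator $N$ on $E_S$, extended by zero to the other modes.
\end{itemize}
We put
\[
\nu=\tom/m,\qquad\kappa=r_+,\qquad\mu_j=|j|^{1/2}+r_j,\qquad\Omega_j=\tom_0j+m\mu_j .
\]
Let $\mathsf De_j^\pm=\pm\ii\Omega_je_j^\pm$ for $j\notin S$, and $\mathsf D=0$ on $E_S$. The last equation is
\begin{equation}\label{F4}
\cF_4:=\cL_\sharp T-T\cD=0,\qquad\cD:=\sum_{i\ge1}\om_i\del_{\theta_i}+\mathsf D+N .
\end{equation}
It takes values in $\bR$, and $\cF=(\cF_1,\dots,\cF_4)$ is smooth tame. With $V=WT$ we have $\cL V=V\cD+O(\cF)$.

The space $E_S$ carries the tangential directions. Consider the odd vectors
\[
\ft_{-1}=(0,1),\qquad\ft_i=\cM\del_{\f_i}u\quad(0\le i\le n),\qquad\text{so that }\ft_i=\del_{\om_i}F .
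\]
Differentiating $F$ in $\f_i$ gives $\cL\ft_i=O(F)$, and $\cL\ft_{-1}=0$. Hence
\begin{equation}\label{nil}
N\,\Pi V^{-1}\ft_i=O(\cF).
\end{equation}
Suppose that the $\Pi V^{-1}\ft_i$ are linearly independent. Then they are a basis of the odd part of $E_S$. Let $N'$ be equal to $N$ on even vectors and to zero on odd ones. By \eqref{nil}, $N=N'+O(\cF)$, and $N'^2=0$.

\begin{defi}
A divisor with index $\ell\in\Z^{n+1}$ is a number
\[
f=\nu\cdot\ell+\sum_{i=1}^d\iota_i\mu_{j_i},\qquad d\in\{0,1,2\},\quad\iota_i=\pm1,\quad j_i\notin S,
\]
where $\ell_0=\iota_1j_1+\iota_2j_2$ if $d=2$. We call it a difference if $d=2$ and $\iota_1=-\iota_2$. For $d=0$ and for differences we require $\ell\ne0$. We say that $X$ is $(\gamma,\tau)$-Diophantine if $|f|\ge\gamma\av\ell^{-\tau}$ for all divisors.
\end{defi}

\begin{defi}\label{fam}
A KAM family of order $n$ consists of a smooth map $\la\mapsto X(\la)$ on an open subset of $\R^{n+1}$ and of a non-empty compact subset $\cO$ which is the closure of its density points. For all $\la\in\cO$ we require that
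\begin{enumerate}
\item $\cF(X(\la))=0$, and the $\Pi V^{-1}\ft_i$ are linearly independent;
\item $X(\la)$ is Diophantine, with constants independent of $\la$;
\item the maps $(\nu,\kappa)$ and $(\om_0,\dots,\om_n)$ are non-degenerate at $\la$;
\item $\f\mapsto u(\f+\cdot\,{\rm e}_0)$ is an embedding of $\T^{n+1}$ into $L^2(\T,\R^2)$.
\end{enumerate}
\end{defi}

\begin{prop}\label{iter}
Let $(X,\cO)$ be a KAM family of order $n$. Let $\la^\circ\in\cO$, $s\ge0$ and $\delta>0$. There is a KAM family $(X^+,\cO^+)$ of order $n+1$ such that, for all $p\in\cO^+$,
\[
\|u^+(p)-u(\la^\circ)\|_s+\max_{-1\le i\le n}|\om_i^+(p)-\om_i(\la^\circ)|\le\delta .
\]
\end{prop}

\begin{rmk}
No smallness of $u$ is assumed. Let us explain the role of $\kappa$. Up to an integer multiple of $\nu_0$, the normalized frequency of a new mode $J$ is $\mu_J=J^{1/2}+\kappa+O(J^{-1/2})$. By item 3 it varies independently of $\nu$, even before the mode is excited. The new frequency is then almost a copy of $\kappa$, and we must separate the two again. This is done by the amplitude of the new mode, which moves $\mu_J$ much more than $\kappa$.
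\end{rmk}

\subsection{The zero-th step}

The following is proved in Section \ref{sstokes}.

\begin{prop}\label{stokes}
There is a set $\mathcal E$ of density one at $0$ such that, for $\la\in\mathcal E$, the Stokes wave of amplitude $\la$ belongs to a KAM family of order $0$, with $S=\{0,1\}$ and $\la\in\cO$.
\end{prop}

\subsection{The $(n+1)$-th step}

We first add a mode with zero amplitude. Let $J>\max S$. Let $\mathsf G$ multiply $e_J^\pm$ by $e^{\mp\ii\theta_{n+1}}$ and fix the other modes. We define $X^J(\la)$ on $\T^{n+2}$ by adding $J$ to $S$, setting $\om_{n+1}=\Omega_J$, replacing $T$ by $T\mathsf G$ and keeping the other data. Then $\cF(X^J(\la))=0$ for $\la\in\cO$. Moreover the even real function
\begin{equation}\label{vJ}
v^J(\la)=J^{-1}\cM^{-1}V\mathsf G(e_J^++e_J^-)
\end{equation}
solves the linearized equation. The next three results are proved in Sections \ref{ssite}, \ref{scont} and \ref{stwist}.

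\begin{prop}\label{site}
For almost every $\la_*\in\cO$ close to $\la^\circ$ there are $\gamma,\tau>0$ such that, for all large $J$, the divisors of $X^J(\la_*)$ satisfy
\begin{equation}\label{poly}
|f|\ge\gamma(J\av\ell)^{-\tau},
\end{equation}
and the vector $\nu$ of $X^J$ is non-degenerate at $\la_*$.
\end{prop}

Fix such a $\la_*$ which is a density point of $\cO$. Write $p=(\la,\e)$ and $p_*=(\la_*,0)$. Let $\Pi_*$ be the operator $\Pi V^{-1}\cM$ of $X^J(\la_*)$.

\begin{prop}\label{cont}
For each large $J$ there are smooth maps $X^+(p)$ and $v(p)$ near $p_*$, with $u^+(p)=u(\la)+\e v(p)$, such that the following holds.
\begin{enumerate}
\item For $\la\in\cO$ one has $X^+(\la,0)=X^J(\la)$, $v(\la,0)=v^J(\la)$, and $\del_\e\om_i^+(\la,0)=0$ for $i\le n$.
\item On a closed set $\cO'$ of density one at $p_*$, one has $\cF(X^+(p))=0$ and $\Pi_*(v(p)-v^J(\la))=0$, and $X^+(p)$ is Diophantine with fixed constants.
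\end{enumerate}
\end{prop}

\begin{prop}\label{twist}
If $J$ is large enough, then $(\nu^+,\kappa^+)$ and $(\om_0^+,\dots,\om_{n+1}^+)$ are non-degenerate at $p_*$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{iter}]
Choose $\la_*$ close to $\la^\circ$, then $J$ large, then $\varrho$ small. Let $\cO^+$ be the closure of the density points of $\cO'\cap\{|p-p_*|\le\varrho,\ \e\ge\varrho/2\}$, a set of positive measure. The required estimate and items 2 and 3 of Definition \ref{fam} are clear.

For item 1, note that $\ft_{n+1}=\e\cM\del_{\theta_{n+1}}v$ and that
\begin{equation}\label{newt}
\Pi_*\del_{\theta_{n+1}}v^J(\la_*)=-\ii J^{-1}(e_J^+-e_J^-).
\end{equation}
This vector is independent of the previous ones, and independence is an open condition.

It remains to prove item 4. At $\la_*$ the kernel of the old operator $\cD$ lies in the range of $\Pi$, by the Diophantine condition and $N^2=0$. So at each point the old tangent space lies in the translate of $\cM^{-1}VE_S$. As $\theta_{n+1}$ varies, $v^J$ describes an ellipse in a plane which meets that space only at $0$. We claim that, for $p$ near $p_*$, the images of $(\f,\theta_{n+1})$ and $(\f',\theta_{n+1}')$ are at distance at least
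\[
c\big(|\f-\f'|+\e|\theta_{n+1}-\theta_{n+1}'|\big).
\]
If the first summand exceeds a large multiple of the second, this follows from the old item 4. Otherwise $\f-\f'=O(\e)$. The difference of the images is then the sum of the tangent vector associated with $\f-\f'$, of $\e$ times a chord of the ellipse, and of an error $o(\e|\theta_{n+1}-\theta'_{n+1}|)$ as $p\to p_*$. The claim follows.
\end{proof}

\subsection{Convergence of the scheme}

We now prove Theorem \ref{main}. By item 3 of Definition \ref{fam} and Lemma \ref{sub}, almost every member of a KAM family has non-resonant $\om$. Starting from the Stokes wave, we apply Proposition \ref{iter} repeatedly and choose such a member at each step. Let $U_n$ be the $n$-th torus in the variables of \eqref{WW}, and let $\om^{(n)}$ be its frequency.

Choose $\delta_n>0$ so small that $|\om^{(n)}\cdot\ell|\ge2n\delta_n$ for $0<|\ell|_1\le n$, and that
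\[
\sup_x|U_n(\f+x{\rm e}_0)-U_n(\f'+x{\rm e}_0)|\ge3\delta_n\qquad\text{if }\f,\f'\in\T^{n+1},\ |\f-\f'|\ge\tfrac1{n+1}.
\]
The passage from conformal variables is continuous on $C^\infty(\T^{n+2})$. So we can perform the next step with
\[
|U_{n+1}-U_n|_{s+n}+\max_{0\le i\le n}|\om_i^{(n+1)}-\om_i^{(n)}|\le2^{-n-1}\min(\delta,\delta_0,\dots,\delta_n).
\]
Then $U_n\to U$ in every norm and $\om_i^{(n)}\to\om_i$ for every $i$. Items 1 and 3 of Definition \ref{torus} follow from the choice of $\delta_n$. The solutions $U_n(\f+\om^{(n)}t+x{\rm e}_0)$ converge in $C^\infty(\T)$, locally uniformly in $t$. The vector field of \eqref{WW} is smooth on $C^\infty(\T,\R^2)$, so the limit solves the integrated equation and is a smooth solution. \qed

\section{Proof of Proposition \ref{red}}\label{sred}

In this section $\equiv$ means equality up to a smoothing operator whose kernel is a smooth tame function of $(\tom,m,\beta,\sigma)$.

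\subsection{Straightening of the transport term}

One has $D_t\cB=\cB\del_t+\cF_2\,\cB\del_x$. Let $W_1=\diag(\al_x,1)\cB$ and $\sa=m^2(1+\sigma_t)^2$. Then $\cL W_1=W_1\sL+O(\cF_2,\cF_3)$, where
\begin{equation}\label{sL}
\sL=\del_t-\begin{pmatrix}0&\del_x\cB^{-1}H\cB\\-\sa&0\end{pmatrix}\equiv\del_t-\begin{pmatrix}0&|D|\\-\sa&0\end{pmatrix}=:\sL_0 .
\end{equation}

\subsection{A space dependent reparametrization of time}

Since $1+\sigma_t>0$, the map $\f\mapsto\f+\sigma(\f)\tom$ is a diffeomorphism. Its inverse has the form $\f\mapsto\f+\vartheta(\f)\tom$, with $\vartheta$ odd. For $\xi\in[0,1]$ set
\[
\Gamma_\xi(\f)=\f+\xi\vartheta(\f)\tom,\qquad\rho_\xi=1+\xi\vartheta_t>0,\qquad\sa_\xi=\sa\circ\Gamma_\xi,
\]
\[
\sA_\xi=\begin{pmatrix}\xi\vartheta_x\sa_\xi H&|D|\\-\sa_\xi&0\end{pmatrix},\qquad\sL_\xi=\del_t-\rho_\xi\sA_\xi .
\]
To see where this comes from, replace $H$ by a constant, so that $|D|=H\del_x$ becomes a differential operator. For $U_\xi=U_0\circ\Gamma_\xi$ the chain rule then gives
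\begin{equation}\label{chain}
\sL_0U_0=0\iff\sL_\xi U_\xi=0,\qquad\text{and in this case }\ \del_\xi U_\xi=\vartheta\sA_\xi U_\xi .
\end{equation}
For the true operator $H$, the last two equations are still compatible up to a smooth kernel.

\begin{lemma}[\bf Exact Egorov identity]\label{egorov}
One has $[\sL_\xi,\ \del_\xi-\vartheta\sA_\xi]\equiv0$.
\end{lemma}

\begin{proof}
We drop the index $\xi$. Since $\del_\xi\rho=\vartheta_t$, the commutator equals
\[
\big((\rho\del_\xi-\vartheta\del_t)\sA\big)+\big(\rho[\sA,\vartheta]-\vartheta[\sA,\rho]\big)\sA ,
\]
where the derivatives in the first term act on the coefficients. The vector field $\rho\del_\xi-\vartheta\del_t$ annihilates $\sa_\xi$. So the first term is $(\rho\vartheta_x-\vartheta\rho_x)\sa_\xi H\diag(1,0)$. For any function $f$ one has $[\sA,f]\equiv f_xH\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. So the second term is the opposite of the first, up to a smoothing operator.
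\end{proof}

Let $\Phi_\xi$ solve $\del_\xi\Phi_\xi=\vartheta\sA_\xi\Phi_\xi$, $\Phi_0=1$. In the variables $(\sqrt{\sa_\xi}\,w,\Lambda\phi)$ its generator is $\vartheta\sqrt{\sa_\xi}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\Lambda$ plus an element of $\cS^0$. By Lemma \ref{flow}, $\Phi_\xi^{\pm1}$ is smooth tame, and conjugation by it preserves the relation $\equiv$. Lemma \ref{egorov} gives $\del_\xi(\Phi_\xi^{-1}\sL_\xi\Phi_\xi)\equiv0$. Therefore
\[
\Phi_1\sL\,\Phi_1^{-1}\equiv\sL_1 .
\]

\subsection{Conclusion of the proof}

Write $\rho=\rho_1$. Then $\rho\cdot(1+\sigma_t)\circ\Gamma_1=1$, so $\rho^2\sa_1=m^2$. With $w'=w/\rho$, the system $\sL_1(w,\phi)=0$ reads, up to smoothing terms,
\begin{equation}\label{local}
w'_t=|D|\phi+\pp w',\qquad\phi_t=-m^2w',\qquad\pp:=\rho^{-1}(m^2\vartheta_xH-\rho_t).
\end{equation}
Let $\cZ(w,\phi)=(mw'+\ii\Lambda\phi,\ mw'-\ii\Lambda\phi)$. The proposition holds with
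\begin{equation}\label{WP}
W=W_1\Phi_1^{-1}\cZ^{-1},\qquad P\equiv-\frac{\pp}2\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\end{equation}
Each factor of $W$ is real and even, because $\beta$, $\vartheta$ and $\sA_\xi$ are odd. \qed

\section{Proof of Proposition \ref{site}}\label{ssite}

\subsection{Floquet solutions of large wave number}

Let $h=J^{-1/2}$. In the next lemma, estimates of functions are meant in $C^\infty(\T^{n+1})$.

\begin{lemma}\label{high}
Let $X$ be Diophantine, with $\cF(X)=0$. Then:
\begin{itemize}
\item[(i)] $r_\pm=\pm\kappa$ and $\kappa=-\frac m2\av{\sigma_x\sigma_t}$.
\item[(ii)] $\mu_J=h^{-1}+\kappa+c_1h+c_2h^2+c_3h^3+O(h^4)$ for some constants $c_i$. In particular, for large $j$,
\[
\mu_{j+1}-\mu_j\ge cj^{-1/2},\qquad2\mu_j-\mu_{j+1}-\mu_{j-1}\ge cj^{-3/2}.
\]
\item[(iii)] With $\Theta=J\al-m\mu_J\cB\sigma-\theta_{n+1}$, one has
\[
V\mathsf Ge_J^+=e^{\ii\Theta}\big(w_\infty+O(h),\ O(h)\big),
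\]
where $w_\infty$ does not depend on $J$ and $|w_\infty|^2=C\al_x^{3/2}a^{-1/2}$ for a constant $C>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $T_\pm(\f)$ and $\pp_\pm(\f)$ be the limits, as $j\to\pm\infty$, of the first diagonal entry of $T$ and of $\pp$. In this limit $\cF_4=0$ becomes
\begin{equation}\label{limit}
\del_t\log T_\pm=\tfrac12\pp_\pm+\ii mr_\pm,\qquad\pp_\pm=\rho^{-1}(\mp\ii m^2\vartheta_x-\rho_t).
\end{equation}
The real part shows that $\rho|T_+|^2$ is constant. The mean gives $r_\pm=\pm\frac m2\av{\vartheta_x/\rho}$. From $\vartheta=-\sigma\circ\Gamma_1$ we get $\vartheta_x/\rho=-\sigma_x\circ\Gamma_1$. Since the Jacobian of $\Gamma_1^{-1}$ is $1+\sigma_t$, item (i) follows.

(ii) We work on $\T^{n+2}$ with $\om_{n+1}=\Omega_J$. Let $U_1=\cZ^{-1}T\mathsf Ge_J^+$. Then
\[
U_1=e^{\ii(Jx-\theta_{n+1})}\Big(\frac{\rho T_+}{2m}+O(h),\ \frac h{2\ii}f\Big),\qquad f=T_++O(h).
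\]
On such functions, up to $O(h^\infty)$, smoothing operators vanish and $H=-\ii$. So $U_1$ solves \eqref{local} with $H=-\ii$, up to $O(h^\infty)$. Put $\nabla=\del_t-\ii mr_J$. Eliminating $w'$ gives
\[
\big(\nabla-\tfrac12\pp_+\big)f=\frac h{2\ii m}\big(\nabla^2-\pp_+\nabla-\ii m^2\del_x\big)f+O(h^\infty).
\]
Write $f$ as a constant times $T_+(1+g)$, with $\av g=0$, and let $\varkappa=r_J-\kappa$. Then $g,\varkappa=O(h)$ and
\[
g_t-\ii m\varkappa=\ii m\varkappa g+h\,\mathcal Q(g,\varkappa)+O(h^\infty),
\]
where $\mathcal Q$ is a differential polynomial independent of $h$. As $\tom$ is Diophantine, the left hand side defines an isomorphism from the pairs $(g,\varkappa)$ onto $C^\infty$. So if $(g,\varkappa)$ is a polynomial in $h$ up to $O(h^k)$, then it is one up to $O(h^{k+1})$. This proves (ii).

(iii) Let $U_0=U_1\circ\Gamma_1^{-1}$ and $U_\xi=U_0\circ\Gamma_\xi$. Each $U_\xi$ has a bounded amplitude and a phase $Jx-\theta_{n+1}+O(h^{-1})$. By non-stationary phase, $HU_\xi=-\ii U_\xi+O(h^\infty)$. Hence \eqref{chain} holds up to $O(h^\infty)$, and Duhamel's formula gives $\Phi_1^{-1}U_1=U_0+O(h^\infty)$. The phase of $U_0$ is $Jx-\theta_{n+1}-m\mu_J\sigma$. Applying $W_1$ we get (iii), with
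\[
w_\infty=\frac{\al_x}{2m}\,\cB\big((\rho T_+)\circ\Gamma_1^{-1}\big).
\]
The formula for $|w_\infty|$ holds because $\rho|T_+|^2$ is constant and $\cB(\rho\circ\Gamma_1^{-1})=m/\sqrt{a\al_x}$.
\end{proof}

\subsection{Conclusion of the proof}

By Lemma \ref{high}(i) we may modify the $r_j$ with $j<0$ outside $\cO$ so that, in $C^2$ near $\la^\circ$,
\begin{equation}\label{C2}
\mu_j=|j|^{1/2}+\kappa\sgn j+O(|j|^{-1/2}).
\end{equation}
The new component of $\nu$ is $J\nu_0+\mu_J$. The non-degeneracy therefore follows from item 3 of Definition \ref{fam}.

A divisor of $X^J$ can be written as
\[
f=\nu\cdot\ell+k\mu_J+\sum_{i=1}^d\iota_i\mu_{j_i},\qquad\ell\in\Z^{n+1},\quad j_i\notin S\cup\{J\},
\]
where $\ell_0=kJ+\iota_1j_1+\iota_2j_2$ if $d=2$. Its index is $(\ell_0-kJ,\ell_1,\dots,\ell_n,k)$. So it suffices to bound $|f|$ from below by a negative power of $M=|\ell|+|k|+J$. For $k=0$ this is the old Diophantine condition, and we may assume $k>0$.

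Call $f$ \emph{transversal} if Lemma \ref{sub}, applied to $(\nu,\kappa)$ at $\la^\circ$, covers it. By \eqref{C2} there are $L$ and $j_*$ such that, for large $J$, $f$ is transversal in each of the following cases:
\begin{itemize}
\item $|\ell|+k\ge L$;
\item all $|j_i|\ge j_*$, and $(\ell,\ k+\sum_i\iota_i\sgn j_i)\ne0$.
\end{itemize}
This includes all divisors with $d=0$. We go through the others, for which $|\ell|+k<L$.

\smallskip\noindent{\sc Case $d=1$.} If $|j_1|<J/2$ or $\iota_1=1$, then $f\ge cJ^{1/2}$. Otherwise $\ell=0$, $k=1$, $j_1\ge J/2$ and $f=\mu_J-\mu_{j_1}$. By Lemma \ref{high}(ii), $|f|\ge cJ^{-1/2}$.

\smallskip\noindent{\sc Case $d=2$, $|j_2|<j_*$.} Here $\iota_1j_1=-kJ+O(1)$, so $f=(k+\iota_1\sqrt k)J^{1/2}+O(1)$. This is large unless $k=1$ and $\iota_1=-1$. In that case $f=\nu\cdot\ell+\iota_2\mu_{j_2}+O(J^{-1/2})$, which is bounded away from zero on $\cO$ by the old Diophantine condition.

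\smallskip\noindent{\sc Case $d=2$, $|j_1|,|j_2|\ge j_*$.} Here $\ell=0$, $k=2$ and $\iota_ij_i=-|j_i|$. Hence $|j_1|+|j_2|=2J$. If some $\iota_i=1$, then $f\ge(2-\sqrt2)J^{1/2}-C$. Otherwise $f=2\mu_J-\mu_{J+l}-\mu_{J-l}$ with $0<l<J$. For $l>J/2$ this is at least $cJ^{1/2}$. For $l\le J/2$ it is at least $cJ^{-3/2}$, by Lemma \ref{high}(ii).

\smallskip
It remains to treat the transversal divisors. Take $\tau_1$ large. By Lemma \ref{sub} and the Borel--Cantelli lemma, applied over all $(\ell,k,J)$, almost every $\la$ satisfies $|\nu\cdot\ell+k\mu_J|\ge\gamma_1M^{-\tau_1}$ for some $\gamma_1>0$. In the same way, for $\tau$ large, almost every $\la$ satisfies $|f|\ge\gamma M^{-\tau}$ for all transversal divisors with $|j_i|\le M^{2\tau_1+5}$.

Finally suppose that some $|j_i|$ is larger. If $f$ is not a difference, then $|f|\ge1$. If it is, then $|j_1-j_2|\le M^2$, and so $|f-\nu\cdot\ell-k\mu_J|\le CM^{-\tau_1-1/2}$. For large $J$ this gives $|f|\ge\frac12\gamma_1M^{-\tau_1}$. \qed

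\section{Proof of Proposition \ref{cont}}\label{scont}

\subsection{The rescaled system}

In this section $J$ is fixed. As in bifurcation from a simple eigenvalue, we put
\[
u^+=u(\la)+\e v,\qquad\om_i^+=\om_i(\la)+\e\varpi_i\quad(-1\le i\le n),\qquad\om^+_{n+1}=\varpi_{n+1}.
\]
We use $(v,\varpi)$ as unknowns in place of $(u^+,\om^+)$. We replace $\cF_1$ by the pair
\[
\widetilde F:=\e^{-1}\big(F(u^+,\om^+)-F^\circ(\la)\big),\qquad\Pi_*(v-v^J(\la)),\qquad\text{where }F^\circ(\la)=F(u(\la),\om(\la)).
\]
Since $u(\la)$ does not depend on $\theta_{n+1}$, Taylor's formula shows that $\widetilde F$ is smooth tame through $\e=0$. Call the resulting system $\widetilde\cF(p,X)$.

Let $X_0(p)$ be given by $v=v^J(\la)$, $\varpi=(0,\dots,0,\Omega_J(\la))$ and the other data of $X^J(\la)$. Then $\widetilde\cF(p,X_0(p))=0$ on $\cO\times\{0\}$. Moreover $F^\circ$ vanishes to infinite order on $\cO$.

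We redefine $\ft_{n+1}=\cM\del_{\theta_{n+1}}v$. Then $\del_{\varpi_i}\widetilde F=\ft_i$ for all $i$. Differentiating $\widetilde F$ in $\theta_{n+1}$ shows that \eqref{nil} holds for all $i$, with $O(\widetilde\cF,F^\circ)$ on the right. By \eqref{newt}, near the base point $(p_*,X_0(p_*))$ the $\Pi V^{-1}\ft_i$ form a basis of the odd part of $E_S$. Thus $N=N'+O(\widetilde\cF,F^\circ)$.

\subsection{The approximate inverse}\label{appinv}

The constants $\gamma,\tau$ will be fixed in Section \ref{meas}. Let $\chi$ be smooth and even, with $\chi=0$ on $[-\frac14,\frac14]$ and $\chi=1$ outside $[-\frac12,\frac12]$. For a divisor $f$ with index $\ell$ put $\chi_f=\chi(\gamma^{-1}\av\ell^\tau f)$.

The operators $\del_t$ and $\cD-N$ are diagonal on Fourier coefficients of functions, and $\ad(\cD-N)$ is diagonal on those of symbols. Some of their eigenvalues vanish identically, and we call the corresponding coefficients \emph{resonant}. The other eigenvalues have the form $\ii mf$, where the index of $f$ differs from the Fourier index by a bounded vector. We replace division by $(\ii mf)^k$, $k=1,2,3$, with multiplication by $\chi_f(\ii mf)^{-k}$.

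These multipliers are smooth tame, both on functions and as maps $\bR\to\bT$. Indeed, each of their derivatives in $X$ is bounded by $\av f^{-1}$ times a power of $\av\ell$. On off-diagonal entries $\av j^{1/2}\le C\av\ell\av f$, which gives the gain of half a derivative. On diagonal entries $f=\nu\cdot\ell+O(\av\ell\av j^{-1/2})$, together with its derivatives in $X$. This gives the limits as $j\to\pm\infty$, with the required rate. For the same reasons, multiplication of the non-resonant coefficients by $1-\chi_f$ is tame on functions and on $\bR$. We denote it by $\Xi$.

Call a family of linear maps \emph{negligible} if it is a finite sum of terms $O(\widetilde\cF)$, $O(F^\circ)$ and $A_1\Xi A_2$, with $A_1,A_2$ smooth tame. We claim that $\del_X\widetilde\cF$ has a smooth tame right inverse $\cT$ modulo negligible maps. The system is triangular in the four groups of unknowns, so it suffices to treat the diagonal blocks.

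\smallskip\noindent{\sc The unknowns $(v,\varpi)$.} Put $\hat v=\cM^{-1}V\zeta$. By Lemma \ref{lin}, modulo negligible terms we have to solve
\[
\cD\zeta+\sum_i\hat\varpi_iV^{-1}\ft_i=V^{-1}Y,\qquad\Pi_*\hat v=Y',
\]
with $N'$ in place of $N$. Fix the even vector $\zeta^0=\Pi\zeta$. The $\Pi$-component of the first equation determines $\hat\varpi$. The other components determine $(1-\Pi)\zeta$ by division, using $(\ii mf+N')^{-1}=(\ii mf)^{-1}-(\ii mf)^{-2}N'$. At the base point the map $\zeta^0\mapsto\Pi_*\hat v$ is the identity. So nearby the second equation determines $\zeta^0$.

\smallskip\noindent{\sc The unknowns $(\beta,\tom_0)$ and $(\sigma,m)$.} Up to $O(\cF_2)$ the equations are
\[
\del_t\cB^{-1}\hat\beta-\hat{\tom}_0=\cB^{-1}Y,\qquad\hat m(1+\sigma_t)+m\del_t\hat\sigma=Y .
\]
In each one the mean determines the constant, and division determines the function.

\smallskip\noindent{\sc The unknowns $(T,r,N)$.} Put $\hat T=TA$. The variation of $\cF_4$ is $T([\cD,A]-\hat\cD)+\cF_4A$. So we solve $[\cD,A]-\hat\cD=T^{-1}Y$. The resonant part of $T^{-1}Y$ consists of the $\theta$-means of its $E_S$-block and of its matrix elements $(e_j^\pm,e_j^\pm)$, $j\notin S$. As $T^{-1}Y\in\bR$ is real and odd, this part equals $-\hat\cD$ for a unique admissible $(\hat r,\hat N)$. On the other coefficients we use $(\ad N')^3=0$ and apply
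\[
\chi_f\sum_{k=0}^2(\ii mf)^{-k-1}(-\ad N')^k .
\]
All these operations respect the symmetries, and the claim is proved.

\smallskip
Let $\cG$ be the set of pairs $(p,X)$ such that $\la\in\cO$ and $X$ is $(\gamma,\tau)$-Diophantine. Let $s_0$ and $K$ be large, and let $(p,X)$ be within $K^{-s_0}$ of $\cG$ in the norm of index $s_0$. Then $\chi_f=1$ for $\av\ell\le K$, so $\Xi$ only sees Fourier indices larger than $K/2$. Also $F^\circ(\la)=O(K^{-\infty})$. Hence \eqref{hyp} holds, and Lemma \ref{NM} gives a smooth family $X(p)$. It equals $X_0(p)$ on $\cO\times\{0\}$, which is item 1. It solves $\widetilde\cF=0$ on the closed set $\cO'=\{p:(p,X(p))\in\cG\}$.

\subsection{Measure estimates}\label{meas}

We show that $\cO'$ has density one at $p_*$. The condition $\la\in\cO$ does, so we only consider the divisors. The point $X^J(\la_*)$ is $(\gamma_0,\tau_0)$-Diophantine for some $\gamma_0\le1$ and $\tau_0$. We take $\gamma=\gamma_0/2$ and $\tau\gg\tau_1\gg\tau_0$, depending only on $\tau_0$ and $n$.

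On the ball $|p-p_*|\le\varrho$, a divisor varies by at most $C\varrho\av\ell$. So the Diophantine condition holds there for $\av\ell\le L:=c\varrho^{-1/(\tau_0+1)}$.

By item 1, the $\la$-derivatives of $\nu^+$ at $p_*$ are those of the family $X^J$. Hence $\nu^+$ is non-degenerate at $p_*$. Up to a constant, $f-\nu^+\cdot\ell$ is bounded in $C^2$. So for small $\varrho$, Lemma \ref{sub} applies to every divisor with $\av\ell>L$.

For these $\ell$ we remove the sets $|\nu^+\cdot\ell|<\av\ell^{-\tau_1}$. We also remove the sets $|f|<\av\ell^{-\tau}$ for the divisors with $|j_i|\le\av\ell^{2\tau_1+3}$. The remaining divisors satisfy $|f|\ge1$ or $|f-\nu^+\cdot\ell|\le C\av\ell^{-\tau_1-1/2}$, and need no further restriction. The measure removed is at most
\[
C\sum_{\av\ell>L}\big(\av\ell^{-\tau_1/2}+\av\ell^{2\tau_1+3-\tau/2}\big)=o(\varrho^{n+2}).
\]
This proves the proposition. \qed

\section{Proof of Proposition \ref{twist}}\label{stwist}

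We fix $\la=\la_*$ and let $h=J^{-1/2}\to0$. Subscripts $0,1,2$ now denote Taylor coefficients in $\e$, and we omit the superscript $+$. Thus $u_1=v^J$, $\om_{i,2}$ is the second coefficient of $\om_i$, and $D_0$, $\cL_0$ are $D_t$, $\cL$ at $\e=0$. Since $p_*$ is a density point of $\cO'$, all the identities valid on $\cO'$ hold to infinite order in $\e$.

\subsection{Oscillating functions}

We add $\arg w_\infty$ to the phase $\Theta$ of Lemma \ref{high}, so that $w_\infty>0$. We write $O(h^d)$ for a sum of boundedly many \emph{harmonics} $e^{\ii k\Theta}g_k$, where $h^{-d}g_k$ is bounded in $C^\infty(\T^{n+1})$. Let $\del_\Theta=-\del_{\theta_{n+1}}$. The local wave number and phase velocity are
\[
\sk=J\al_{0x}\asymp h^{-2},\qquad\sv=\sqrt{a_0/\sk}\asymp h,\qquad\sk\sv^2=a_0 .
\]
By \eqref{F123}, $\Theta_x=\sk+O(h^{-1})$ and $D_0\Theta=-\sk\sv+O(1)$. So on a harmonic $k\ne0$ we have $\del_x\simeq\sk\del_\Theta$ and $D_0\simeq-\sv\del_x$, with relative error $O(h)$. Also $H=-\ii\sgn k$ up to $O(h^\infty)$. In particular the positive harmonics of a holomorphic function are $O(h^\infty)$.

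\begin{lemma}\label{wkb}
On the harmonics $\pm1$, $D_0^{-1}$ maps $O(h^d)$ to $O(h^{d+1})$. On the harmonics $\pm2$, $\cL_0^{-1}$ maps $O(h^d)$ to $O(h^d)$.
\end{lemma}

\begin{proof}
On the harmonic $1$, $hD_0=-\ii\sqrt{a_0\al_{0x}}+O(h)$. On the harmonic $2$,
\[
\diag(h,1)\,\cL_0\diag(1,h)=\begin{pmatrix}-2\ii\sqrt{a_0\al_{0x}}&-2\al_{0x}\\a_0&-2\ii\sqrt{a_0\al_{0x}}\end{pmatrix}+O(h),
\]
and this matrix has determinant $-2a_0\al_{0x}\ne0$. A truncated Neumann series gives approximate solutions of the stated size, with error $O(h^k)$ for any $k$. By \eqref{poly}, the true inverses lose only a fixed power of $J$ and a fixed number of derivatives. In a given norm, multiplication by $e^{\pm\ii\Theta}$ costs a power of $J$. Taking $k$ large in terms of the norm proves the lemma.
\end{proof}

\subsection{The first two orders}

Set
\[
\st=2\al_{0x}w_\infty|z_{0x}|^{-2},\qquad\sE=\st e^{-\ii\Theta},\qquad\sw=\st|z_{0x}|^2/\sk=2h^2w_\infty .
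\]
The function $\st$ is positive and independent of $J$. By Lemma \ref{high}(iii),
\begin{equation}\label{action}
\sw^2\sv=Ch^5\al_{0x},\qquad C>0 .
\end{equation}
From \eqref{vJ}, Lemma \ref{high}(iii) and \eqref{Minv} we get $z_1=O(h^2)$, $z_{1x}=z_{0x}\sE+O(h)$ and $q_1=O(h)$. The first identity in \eqref{euler} gives $b_1=(\bar q_1-D_0z_1)/z_{0x}$. Since $b_1$ is real and $q_1$ is holomorphic,
\begin{equation}\label{first}
q_1=\bar z_{0x}\sv\sE+O(h^2),\qquad b_1=\sv(\sE+\bar\sE)+O(h^2).
\end{equation}

At the second order we have
\[
\cL_0\cM u_2+\sum_{i\le n}\om_{i,2}\ft_i+\om_{n+1,1}\ft_{n+1}=-R,\qquad\Pi_*u_2=0,
\]
where $\ft_{n+1}=\cM\del_{\theta_{n+1}}u_1$ and
\[
R=\Big(\Im(\dot z_1\bar z_{1x}),\ \ \tfrac12|q_1|^2-\Re\big(q_1(\dot z_1+b_0z_{1x})\big)\Big).
\]
By the argument of Section \ref{appinv}, with exact division, this problem has a unique solution. It splits according to the harmonics, and $R$ contains only the harmonics $0,\pm2$. So $\om_{n+1,1}=0$, and $u_2$ contains only these harmonics.

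The harmonic $0$ of $R$ is $O(h^2)$. For the first component this follows from
\[
2\Im(\dot z_1\bar z_{1x})=\om\cdot\del_\f\Im(z_1\bar z_{1x})-\del_x\Im(z_1\overline{\dot z_1}).
\]
For the second it follows from $q_1=O(h)$ and the holomorphy of $q_1$ and $z_1$. On the harmonic $0$ the linear problem does not depend on $J$. Hence the harmonic $0$ of $u_2$ is $O(h^2)$, and
\begin{equation}\label{slow}
\om_{i,2}=O(h^2)\qquad(i\le n).
\end{equation}

By Lemma \ref{wkb} and holomorphy, we can write
\[
z_{2x}=z_{0x}\,g\,\sE^2+O(h^2),\qquad q_2=\bar z_{0x}\sv\,g'\,\sE^2+O(h^2),
\]
where $g,g'$ are functions on $\T^{n+1}$ of size $O(h^{-d})$, for some integer $d\ge0$. Let $A=a|z_x|^2$. Expanding \eqref{euler} and using \eqref{first}, we find $A_1=O(h)$ and
\begin{align*}
b_2/\sv&=\bar g'\bar\sE^2+(g-1)\sE^2-\st^2+O(h^{1-d}),\\
A_2/A_0&=(g-2g')\sE^2+\st^2+O(h^{1-d}).
\end{align*}
For the second line we used that, to leading order,
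\[
(1+\ii D_tq)z_{0x}/A_0=1-\e\sE+\e^2\big((1-2g')\sE^2+\st^2\big).
\]
Since $b_2$ and $A_2$ are real, $g=2$ and $g'=1$ up to $O(h^{1-d})$. So $d$ can be lowered step by step to $0$. We obtain the following expansions modulo $\e^3$, where each coefficient has an error $O(h)$:
\begin{equation}\label{second}
\begin{aligned}
z_x/z_{0x}&=1+\e\sE+2\e^2\sE^2,&(b-b_0)/\sv&=2\e\st\cos\Theta+\e^2\st^2(2\cos2\Theta-1),\\
(q-q_0)/(\bar z_{0x}\sv)&=\e\sE+\e^2\sE^2,&a/a_0&=1-2\e\st\cos\Theta+2\e^2\st^2(1-\cos2\Theta).
\end{aligned}
\end{equation}

\subsection{The frequency corrections}

Let
\[
I=\av{\sk\sv\st^2\al_{0x}}=c/h,
\]
where $c>0$ does not depend on $J$.

\begin{lemma}\label{corr}
One has
\[
\om_{n+1,2}=\tfrac12I+O(1),\qquad J\tom_{0,2}=I+O(1),\qquad m_2=O(h),\qquad\kappa_2=O(h).
\]
The first order coefficients of $\tom_0$ and $m$ vanish.
\end{lemma}

\begin{proof}
{\sc The new frequency.} The pair $(w,\phi)=\cM\del_\Theta v$ solves $\cL(w,\phi)=0$ to all orders in $\e$. Let $(w_0,\phi_0)$ be its value at $\e=0$. We test the equation against $(\phi_0,-w_0)$, test the equation at $\e=0$ against $(\phi,-w)$, and subtract. This gives
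\begin{equation}\label{solv}
\big\langle w(D_t-D_0)\phi_0+w_0(D_t-D_0)\phi+(a-a_0)ww_0\big\rangle=0 .
\end{equation}
By the definition of $\cM$, \eqref{Minv} and \eqref{second}, we have modulo $\e^2$
\[
w=-\sw(\sin\Theta+2\e\st\sin2\Theta)+O(h^3),\qquad\phi_x=\sk\sv w+O(h^2).
\]
Moreover $\del_{\theta_{n+1}}\phi_0=-\sv w_0+O(h^4)$. By \eqref{second}, modulo $\e^3$,
\[
2\sk\sv(b-b_0)+a-a_0=2a_0(\e\st\cos\Theta+\e^2\st^2\cos2\Theta)+O(h).
\]
The mean over $\Theta$ of $2\cos2\Theta\sin^2\Theta+4\sin2\Theta\sin\Theta\cos\Theta$ is $\frac12$. Using also \eqref{slow}, the coefficient of $\e^2$ in \eqref{solv} gives
\[
\tfrac12\av{\sw^2a_0\st^2}-\om_{n+1,2}\big(\av{\sw^2\sv}+O(h^6)\big)=O(h^5).
\]
With \eqref{action} and $a_0=\sk\sv^2$, this is the first formula.

\smallskip\noindent{\sc The drift.} At the first order, $\cF_2=0$ reads $D_0\beta_1+b_1\al_{0x}=\tom_{0,1}$. So $\tom_{0,1}=0$ and, by Lemma \ref{wkb},
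\[
\beta_{1x}=2\al_{0x}\st\cos\Theta+O(h).
\]
At the second order it reads $D_0\beta_2+b_1\beta_{1x}+b_2\al_{0x}+O(h^2)=\tom_{0,2}$. The harmonic $0$ of $b_1\beta_{1x}+b_2\al_{0x}$ is $\sv\st^2\al_{0x}+O(h^2)$. Averaging against the $D_0$-invariant density $\al_{0x}$ gives the second formula. It also follows that the harmonic $0$ of $\beta_2$ is $O(h)$.

\smallskip\noindent{\sc The constants $m$ and $\kappa$.} Let $\mathsf g=\sqrt{a\al_x}$ and $\varsigma=\cB\sigma$. By \eqref{F123} and Lemma \ref{high}(i),
\[
m(1+D_t\varsigma)=\mathsf g,\qquad\kappa=-\tfrac12\av{\varsigma_x\mathsf g}.
\]
In the product $a\al_x$ the leading terms of order $\e$ cancel, by \eqref{second} and the formula for $\beta_{1x}$. So do the leading terms of the harmonic $0$ at order $\e^2$. Hence $\mathsf g_1$ and the harmonic $0$ of $\mathsf g_2$ are $O(h)$. At the first order we get $m_1=0$ and, by Lemma \ref{wkb}, $\varsigma_1=O(h^2)$. At the second order, the harmonic $0$ of $m_2(1+D_0\varsigma_0)+m_0D_0\varsigma_2$ is then $O(h)$. So $m_2$ and the harmonic $0$ of $\varsigma_2$ are $O(h)$. Finally $\kappa_2=-\frac12\av{\varsigma_{2x}\mathsf g_0+\varsigma_{1x}\mathsf g_1+\varsigma_{0x}\mathsf g_2}=O(h)$.
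\end{proof}

On a flat background, the first two formulas are the classical Stokes correction of the frequency and the Stokes drift.

\subsection{Conclusion of the proof}

Let $\mu=\nu_{n+1}-J\nu_0=(\om_{n+1}-J\tom_0)/m$. By \eqref{slow} and Lemma \ref{corr}, at $p_*$ we have
\[
\del_\e^2\mu=-I/m+O(1),\qquad\del_\e^2(\nu_0,\dots,\nu_n,\kappa)=O(h).
\]
Suppose that the first and second derivatives of $l\cdot(\nu_0,\dots,\nu_n,\kappa)+l'\mu$ vanish at $p_*$, with $l\in\R^{n+2}$ and $l'\in\R$. The $\la$-derivatives are those of the old family, and the ones of $\mu=\mu_J$ are bounded uniformly in $J$. So the old non-degeneracy gives $|l|\le C|l'|$. The derivative $\del_\e^2$ gives $|l'|\le Ch^2|l|$. For large $J$ this forces $(l,l')=0$.

We argue in the same way for $l\cdot(\om_0,\dots,\om_n)+l'\om_{n+1}$. The $\la$-derivatives give $|l|\le Ch^{-2}|l'|$. By \eqref{slow} and Lemma \ref{corr}, $\del_\e^2$ gives $|l'|\le Ch^3|l|$. Again $(l,l')=0$. \qed

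\section{Proof of Proposition \ref{stokes}}\label{sstokes}

\subsection{The invariants of a Stokes wave}

We use the classical existence theorem \cite{LC,BT}. For small $\la$, equation \eqref{F} with $n=0$ has an even solution, real analytic in $(\la,x)$, with $\om_{-1}=0$, $\om_0=-c$ and
\[
z_x=1+\la e^{-\ii x}+2\la^2e^{-2\ii x}+O(\la^3),\qquad\Psi_x=c(z_x-1),\qquad c=1+\tfrac12\la^2+O(\la^3).
\]
By \eqref{euler}, $D_t=-c|z_x|^{-2}\del_x$ and $a|z_x|^2=z_x-\ii cq_x/\bar z_x=1+\la^2+O(\la^3)$. The equations $\cF_2=\cF_3=0$ are solved by quadratures. With $\mathsf g=\sqrt{a\al_x}$,
\[
\al_x=\frac{|z_x|^2}{\av{|z_x|^2}},\qquad\tom_0=-\frac c{\av{|z_x|^2}},\qquad m=\av{\mathsf g\al_x}.
\]
It follows that $\mathsf g-1$, $m-1$ and $\sigma$ are $O(\la^3)$, and that
\[
\al=x+2\la\sin x+2\la^2\sin2x+O(\la^3),\qquad\nu=-1+\tfrac12\la^2+O(\la^3).
\]
The expression for $\kappa$ in Lemma \ref{high}(i) becomes
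\[
\kappa(\la)=-\frac{\av{(\mathsf g-m)^2\al_x}}{2m\tom_0}.
\]
It is analytic in $\la$ and $O(\la^6)$.

We claim that it does not vanish for small $\la\ne0$. Otherwise $a\al_x=m^2$. Then \eqref{euler} shows that $Z=z_x/\al_x$, as a periodic function of $\al$, solves $\tom_0^2Z'=\ii(m^2Z-1)$. Since $\nu^{-2}\notin\Z$, this forces $Z=m^{-2}$, and the surface is flat. This contradiction proves the claim.

So $\kappa\sim C\la^k$ with $C\ne0$ and $k\ge6$. Hence $\nu'\kappa''-\nu''\kappa'\sim Ck(k-2)\la^{k-1}$. Thus $(\nu,\kappa)$ and $\om_0$ are non-degenerate for all small $\la>0$.

\subsection{Diagonalization}

The M\"obius map $e^{\ii x}\mapsto(e^{\ii x}-\la)/(1-\la e^{\ii x})$ has argument $x+2\la\sin x+\la^2\sin2x+O(\la^3)$. Composition with it commutes with $H$ modulo constants. Therefore
\[
\del_x\cB^{-1}H\cB=|D|+\la^2\del_x[H,\sin2x]\del_x+O(\la^3),
\]
with a smoothing remainder. The term of order $\la^2$ only couples $e^{\ii x}$ with $e^{-\ii x}$. By \eqref{sL} and \eqref{WP},
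\[
(\ii m)^{-1}\cL_\sharp=L^0+Q,\qquad Q=\la^2Q_2+O(\la^3)\quad\text{in }\bR .
\]
Here $L^0e_j^\pm=\pm d_je_j^\pm$ for $j\ne0$, with $d_j=\nu j+|j|^{1/2}$, and $L^0$ is a fixed nilpotent matrix on the mode $0$. The matrix elements are real, by the symmetries. Each nonzero element of $Q_2$ has one index in $S=\{0,1\}$.

The $d_j$ with $j\notin S$ are more than $1/2$ apart from each other and from $0$. We group the basis vectors into \emph{clusters}. These are the basis of $E_S$, the pairs $\{e_j^+,e_{j'}^-\}$ with $j,j'\notin S$ and $|d_j+d_{j'}|\le\frac1{10}$, and the remaining singletons. The spectra of $L^0$ on distinct clusters are more than $\frac1{10}$ apart.

Let $\mathsf P_C$ be the Riesz projection of $L^0+Q$ along a contour at distance $\frac1{20}$ from the spectrum of the cluster $C$. There the resolvent $R^0$ of $L^0$ is a uniformly bounded Fourier multiplier, and
\[
\|(R^0Q)^k\|_{0,s}\le k^{s+1}C^k\|Q\|_{0,0}^{k-1}\|Q\|_{0,s}.
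\]
So for small $\la$ the Neumann series converges in $\cS^0$, uniformly in $C$. Define $T^1e=\mathsf P_Ce$ for $e\in C$. Then $T^1=1+O(\la^2)$ in $\cS^0$, and it conjugates $L^0+Q$ to $L^0+Z$, where $Z$ is block diagonal.

On a cluster $C$ outside $E_S$, the term of $\mathsf P_C$ which is linear in $Q$ has no matrix elements within $C$. So the block of $Z$ is that of $Q$ up to $O(\la^4)$, and it is $O(\la^3)$. In a pair, $|j|^{1/2}\le C|j+j'|$, so the off-diagonal elements are $O(\la^3\av j^{-\infty})$. As long as the cluster does not change, the $\la$-derivative of its block is $O(\la^2)$. To see this, translate the contour along with the cluster. Differentiating $R^0$ then only costs the distance of the Fourier index from the cluster, which is absorbed by the decay of $Q$.

Let $r'_j$ be the diagonal element of $Z$ at $e_j^+$, and let $f'$ denote the divisors formed with $r'$. Let $\la\in[\la_0,2\la_0]$ and $\gamma=\la_0^{5/2}$. Up to sign, the only divisors which can be smaller than $\frac14$ are
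\[
\nu\ell+\mu'_j\qquad\text{and}\qquad\nu\ell+\mu'_j+\mu'_{j'},\qquad\text{with }\ell\ge1\text{ and }\av j,\av{j'}\asymp\ell^2 .
\]
There are $O(\ell^2)$ of them for each $\ell$. The inequality $|f'|\le2\gamma$ confines $\la$ to an interval on which $\nu$ varies by $O(\gamma/\ell)$. There the relevant sums $d_j+d_{j''}$ are monotone and vary by $O(\gamma)$. So the clusters involved change a bounded number of times, and on each piece $\del_\la f'\ge\la_0\ell/2$. The set where some $|f'|<2\gamma\av\ell^{-3}$ thus has measure at most
\[
C\sum_{\ell\ge1}\ell^2\,\frac{\gamma\ell^{-3}}{\la_0\ell}=O(\la_0^{3/2}).
\]
Let $\mathcal E$ be the union of the complements of these sets, over all small dyadic $\la_0$. It has density one at $0$.

Let $\la\in\mathcal E$. In each pair the two diagonal elements of $L^0+Z$ differ by a divisor $f'$. So the block has real eigenvalues and is diagonalized by a real matrix $1+O(\la^{1/2}\av j^{-\infty})$ with unit diagonal. The eigenvalues give $r_j=r_j'+O(\la^{7/2}\av j^{-\infty})$. We obtain a real, even $T=1+O(\la^{1/2})$ in $\cS^0$ and an $N$ solving \eqref{F4}. All divisors satisfy $|f|\ge\gamma\av\ell^{-3}$.

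\subsection{Conclusion of the proof}

We check that $T$ can be taken in $\bT$. Write $Te_j^+=e^{\ii jx}(T_j,T_j')$. The second component of \eqref{F4} shows that $|j|^{1/2}T_j'$ is bounded in $C^\infty$. The first component gives
\[
\tom_0\del_xT_j-\tfrac12\pp_\pm T_j-\ii mr_jT_j=O(|j|^{-1/2}),\qquad j\to\pm\infty.
\]
Let $T_\pm$ be periodic solutions of \eqref{limit} close to $1$, with $r_\pm=\pm\kappa(\la)$ and with real Fourier coefficients. Put $g_j=T_j/T_\pm$. Then
\[
\tom_0\del_xg_j-\ii m(r_j-r_\pm)g_j=O(|j|^{-1/2}).
\]
Taking the mean gives $r_j=r_\pm+O(|j|^{-1/2})$, and then $g_j=\av{g_j}+O(|j|^{-1/2})$. We divide the columns $Te_j^\pm$ by the real number $\av{g_j}$, which is close to $1$. Now $T$ is an admissible invertible element of $\bT$.

The vectors $V^{-1}\ft_{-1}$ and $V^{-1}\ft_0$ are independent and lie in $\ker\cD\subset E_S$. So item 1 of Definition \ref{fam} holds at $\la$. Item 4 holds because the first Fourier coefficient of $y$ is not zero.

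Finally we apply Sections \ref{appinv} and \ref{meas} to the equation $\cF_4=0$ alone, with the amplitude as parameter. The other three equations are already solved, and $\nu'\ne0$. This extends $(T,r,N)$ to a smooth family which is a Diophantine solution on a closed set of density one at $\la$. On that set $r_+$ equals the explicit function $\kappa$, by Lemma \ref{high}(i). So the two have the same derivatives at $\la$, and item 3 holds nearby. We take for $\cO$ the closure of the density points of this set in a small interval around $\la$. \qed

\appendix
\section{Technical Lemmata}

The first lemma is a variant of the Nash--Moser theorem with approximate inverse \cite{Ze}. The spaces $\mathbf X$ and $\mathbf Y$ are products of those used above. Their norms are logarithmically convex in $s$, and the truncations $S_K$ to $\av\ell\le K$ are smoothing operators.

\begin{lemma}[\bf Nash--Moser]\label{NM}
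Let $\cF(p,X)\in\mathbf Y$ and the linear maps $\cT(p,X):\mathbf Y\to\mathbf X$ be smooth tame near a zero $(p_*,X_*)$ of $\cF$, with $p$ in a finite dimensional space. Let $\cG$ be a non-empty set of pairs $(p,X)$. Assume that there is $s_0$ such that, near $(p_*,X_*)$, for all large $K$ and all $s$,
\begin{equation}\label{hyp}
\|(\del_X\cF\,\cT-1)\cF\|_0\le C\|\cF\|_{s_0}^2+C_sK^{-s}(1+\|X\|_{s+s_0})
\end{equation}
whenever $\dist_{s_0}((p,X),\cG)\le K^{-s_0}$. Let $X_0(p)$ be smooth, with $X_0(p_*)=X_*$. Then there is a smooth map $X(p)$ near $p_*$ such that
\begin{itemize}
\item[(i)] $X(p)=X_0(p)$ if $\cF(p,X_0(p))=0$;
\item[(ii)] $\cF(p,X(p))=0$ if $(p,X(p))\in\cG$.
\end{itemize}
\end{lemma}

\begin{proof}
Enlarge $s_0$ so that the following holds on a ball around $(p_*,X_*)$ in the norm of index $s_0$. The maps $\cF$ and $\cT\cF$ satisfy tame estimates with loss $s_0$. The maps $\cT$, $\del_X\cF$ and $\del_X^2\cF$ are bounded from $\|\cdot\|_{s_0}$ to $\|\cdot\|_0$.

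Let $K_k=K_0^{(3/2)^k}$, and let $B$ be a closed ball centered at $p_*$. Given $X_k$, put
\[
\delta_k(p)=\dist_{s_0}((p,X_k(p)),\cG),\qquad B_k=\{p\in B:\delta_k\le K_k^{-s_0}\}.
\]
By mollification choose a smooth $\chi_k:B\to[0,1]$, supported in $B_k$ and equal to $1$ where $\delta_k\le\frac12K_k^{-s_0}$. Its derivatives of order $d$ are $O\big((K_k^{s_0}(1+{\rm Lip}\,\delta_k))^d\big)$. Define
\[
X_{k+1}=X_k+\Delta_k,\qquad\Delta_k=-\chi_kS_{K_k}(\cT\cF)(p,X_k),\qquad\epsilon_k=\sup_{B_k}\|\cF(p,X_k)\|_0 .
\]
For $s\ge s_0$ we have $1+\|X_{k+1}\|_s\le C_sK_k^{s_0}(1+\|X_k\|_s)$. Since $K_0\cdots K_{k-1}\le K_k^2$, this gives $\|X_k\|_s\le C_sK_k^{3s_0}$, uniformly in $K_0\ge2$. Interpolating between the indices $0$ and $10s$, we get on $B_k$
\begin{equation}\label{int}
\|\cF(p,X_k)\|_s+\|\Delta_k\|_s\le C_sK_k^{s_0}\epsilon_k^{9/10}.
\end{equation}

We prove by induction that $\epsilon_k\le K_k^{-20s_0}$, if $K_0$ is large and then $B$ is small. By \eqref{int}, this bound gives $\|\Delta_k\|_{s_0}\le CK_k^{-17s_0}$. So the iterates stay in the domain, and $\chi_k=1$ on $B_{k+1}$. Taylor's formula and \eqref{hyp} then give, for every $s$,
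\[
\epsilon_{k+1}\le CK_k^{2s_0}\epsilon_k^{9/5}+C_sK_k^{3s_0-s},
\]
which closes the induction. The same inequality improves any bound $\epsilon_k=O(K_k^{-A})$ with $A\ge20s_0$ to $O(K_k^{-11A/10})$. So $\epsilon_k$ and all the $\|\Delta_k\|_s$ are $O(K_k^{-\infty})$, and $X_k\to X$ uniformly in every norm.

Item (i) is clear. If $(p,X(p))\in\cG$, then $\delta_k(p)\le\sum_{i\ge k}\|\Delta_i\|_{s_0}$. Hence $p\in B_k$ for all $k$, which gives (ii).

It remains to prove smoothness. Fix $d$. The iterates lie in a compact set, on which the derivatives of $\cT\cF$ of order at most $d$ are bounded from some $\|\cdot\|_{s_d}$ to $\|\cdot\|_0$, with $s_d\ge s_0$. Suppose that $\|\del_p^iX_k\|_{s_d}\le M_k^i$ for $1\le i\le d$, with $M_k\ge1$. By the chain rule, the same holds at step $k+1$ with $M_{k+1}=CK_k^{s_0+s_d}M_k$. So the $C^d$ norm of $\Delta_k$ grows at most like a power of $K_k$. Interpolation in $p$ gives $\Delta_k=O(K_k^{-\infty})$ in $C^{d-1}$, for every norm $\|\cdot\|_s$.
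\end{proof}

\begin{lemma}[\bf Sublevel sets]\label{sub}
Let $g$ be a smooth map into $\R^d$, non-degenerate at $p_*$. There are a ball $B$ centered at $p_*$ and constants $c,C>0$ with the following property. Let $f=l\cdot g+R$, where $l\in\Z^d\setminus\{0\}$ and the first and second derivatives of $R$ are bounded by $c|l|$ on $B$. Then
\[
|\{p\in B:|f(p)|\le\delta\}|\le C\delta^{1/2}\qquad\text{for }\delta\le1 .
\]
\end{lemma}

\begin{proof}
By compactness of the unit sphere, we can choose $B$ and $c$ so that for each $l$ there are a unit vector $e$ and $i\in\{1,2\}$ with $|\del_e^i(l\cdot g)|\ge2c|l|$ on $B$. Then $|\del_e^if|\ge c$. On each line parallel to $e$ the sublevel set has length at most $C\delta^{1/i}$. Fubini's theorem concludes the proof.
\end{proof}

\begin{lemma}[\bf Flows]\label{flow}
Let the real smooth function $f_\xi$ and the symbol $B_\xi\in\cS^0$ be continuous in $\xi\in[0,1]$, and let $\mathbb J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The propagator $\Phi$ of
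\[
\del_\xi U=(f_\xi\mathbb J\Lambda+B_\xi)U,
\]
between any two values of $\xi$, is smooth tame in $(f,B,U)$. Moreover $(f,B,K)\mapsto\Phi K\Phi^{-1}$ is smooth tame on smoothing operators.
\end{lemma}

\begin{proof}
The symmetric part of $f\mathbb J\Lambda$ is $\frac12\mathbb J[f,\Lambda]$, which is bounded on $L^2$. Derivatives in $\f$ commute with $\Lambda$ and act as derivations on symbols. Since $\Lambda$ has order less than one, Leibniz' rule and interpolation give, locally uniformly in $(f,B)$,
\[
\big|\del_\xi\|U\|_{H^s}\big|\le C_s\big(\|U\|_{H^s}+(\|f\|_{s+1}+\|B\|_{0,s+1})\|U\|_{L^2}\big).
\]
Galerkin approximation and Gronwall's lemma give existence, uniqueness and tame bounds. By Duhamel's formula, the derivatives in $(f,B)$ are iterated integrals of products of propagators and of variations of the generator. So they are tame as well.

The kernel of $\Phi K\Phi^{-1}$ is obtained from that of $K$ by applying $\Phi$ in $x$ and the transpose of $\Phi^{-1}$ in $x'$. The latter solves an equation of the same form. The estimates are not affected by one more passive variable, so the last claim follows.
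\end{proof}

\end{document}
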